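\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title{Willmore Minimizers for Non-orientable Surfaces of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every closed non-orientable surface and every $n\ge4$, the infimum of the Willmore energy among immersions into $\R^n$ is less than $8\pi$ and is attained by a smooth embedding. This was known for the projective plane and the Klein bottle. Together with the theorems of Simon and Bauer--Kuwert, it gives a Willmore minimizer for every closed surface in every codimension at least two. In $\R^4$ we also prescribe the regular homotopy class: for non-orientable genus $k$, there is an embedded minimizer for each normal Euler number $e\equiv 2k \pmod 4$ with $3|e|\le 2k+4$.
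\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected surface. An immersion $f:M\to\R^n$ with mean curvature vector $H$ has Willmore energy
\[
\W(f)=\int_M|H|^2\,\dd A ,
\]
and we write $\beta_n(M)$ for the infimum of $\W$ over all smooth immersions of $M$ into $\R^n$. The Willmore problem asks whether this infimum is attained, and by which surface. The minimizer is the round sphere for $M=\Sp^2$, and the Veronese surface for $M=\R P^2$ and $n\ge4$, by Li and Yau \cite{LY}. For the torus it is the Clifford torus, by Marques and Neves \cite{MN} when $n=3$ and by Ni and Wang \cite{NW2} for all $n$.

For orientable surfaces of any genus, existence is known. Simon \cite{Si} reduced it to two strict inequalities. The first is $\beta_n(M)<8\pi$, which follows from comparison with Lawson's minimal surfaces \cite{La,KP,K89}. The second concerns connected sums, and was proved by Bauer and Kuwert \cite{BK} following an idea of Kusner \cite{K96}.

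Less is known for the non-orientable surface $N_k$, the connected sum of $k$ projective planes. Breuning, Hirsch and M\"ader-Baumdicker \cite{BHM} proved that the Klein bottle $N_2$ has a minimizer in $\R^n$ for $n\ge4$. Hirsch and M\"ader-Baumdicker \cite{HM} conjectured that it is Lawson's bipolar surface $\widetilde\tau_{3,1}$. Ni and Wang \cite{NW1} obtained lower bounds for Klein bottles in a range of conformal classes, and constructed flat ones with energy below $8\pi$. Kusner \cite{K96} conjectured that $\W\ge6\pi$ for every closed surface other than the sphere. In $\R^4$ this was proved for nonzero normal Euler number by Bernstein--Ketover \cite{BeK} and Carlotto--Li--Wang \cite{CLW}.

To our knowledge, neither the inequality $\beta_n(N_k)<8\pi$ nor the existence of a minimizer was known for general $k$. The usual comparison surfaces do not give the inequality. Every immersion of $N_k$ into $\R^3$ has a double point, and so has energy at least $8\pi$. A connected sum with the Veronese surface adds about $2\pi$ to the energy. In this paper we settle both questions.

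\begin{theorem}\label{thm-main}
Let $k\ge1$ and $n\ge4$. Then $\beta_n(N_k)<8\pi$, and $\beta_n(N_k)$ is attained by a smooth embedding of $N_k$ into $\R^n$.
\end{theorem}

In $\R^4$, the regular homotopy class of an immersion $f$ is determined by the Euler number $e(f)$ of its normal bundle \cite{Hi}. An embedding of $N_k$ has $e(f)\equiv2k \pmod 4$, by Whitney's congruence (see \cite{Ma}). Let $\beta(M,e)$ be the infimum of $\W$ over the immersions of $M$ into $\R^4$ with Euler number $e$.

\begin{theorem}\label{thm-euler}
Let $k\geq1$, $e\equiv2k\pmod4$ and $3|e|\le2k+4$. Then $\beta(N_k,e)<8\pi$, and $\beta(N_k,e)$ is attained by a smooth embedding of $N_k$ into $\R^4$ with Euler number $e$.
\end{theorem}

Hence $N_k$ has at least $k/6$ embeddings into $\R^4$ which are Willmore surfaces of energy below $8\pi$ and are pairwise not M\"obius congruent. For $k\le4$, Theorem \ref{thm-euler} lists all the classes whose infimum is below $8\pi$. We do not determine the values of the infima, and Kusner's conjecture is not proved here.

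The main new step is the construction of the comparison surfaces. We start from a branched double cover of a great sphere in $\Sp^4$, which has energy $8\pi$. Lamm and Sch\"atzle \cite{LS} perturbed such covers to obtain conformal tori with energy close to $8\pi$. We choose the perturbation to be an eigenfunction with eigenvalue in $(0,2)$ which is conformal at every branch point. A perturbation of size $\varepsilon$ then lowers the energy by a multiple of $\varepsilon^2$. Near each branch point the perturbed surface is modelled on the complex curve $(z^2,z)$. Oliveira's minimal M\"obius band \cite{Ol} has the same end, and using it instead changes the energy only by $O(\varepsilon^3)$. So a cross-cap can be added at any branch point without losing the gain.

The existence proof follows the scheme of Simon and Bauer--Kuwert, in the framework of weak conformal immersions due to Kuwert--Li \cite{KL} and Rivi\`ere \cite{R14}. We give it in full, because it must cover non-orientable surfaces of all genera and keep track of the Euler number.

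\medskip
\noindent{\bf Plan of the paper.} Section \ref{sec2} fixes the notation and states the known results that we use. Section \ref{sec3} constructs the surfaces with energy below $8\pi$. Section \ref{sec4} shows that an infimum below $8\pi$ is attained, and proves the two theorems. Two auxiliary lemmas are proved in the Appendix.

\section{Willmore energy and weak immersions}\label{sec2}

\subsection{Willmore energy and Euler number}
Let $B$ be the second fundamental form of $f$, so that $H=\frac12\operatorname{tr}B$, and let $B^\circ$ be its trace-free part. Set $\E(f)=\frac12\int_M|B^\circ|^2\,\dd A$. The Gauss--Bonnet theorem gives
\begin{equation}\label{eq-GB}
\W(f)=\E(f)+2\pi\chi(M),\qquad \int_M|B|^2\,\dd A=4\W(f)-4\pi\chi(M).
\end{equation}
The measure $|B^\circ|^2\dd A$ is invariant under conformal changes of the ambient metric. We therefore identify $\Sp^n$ with $\R^n\cup\{\infty\}$ and pass freely between the two. For an immersion into the unit sphere, $\W$ equals the energy computed in $\R^{n+1}$, and it is at least the area.

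\begin{lemma}[\cite{LY}]\label{lem-LY}
Every immersion of a closed connected surface has $\W\ge4\pi$, with equality only for a round sphere. If $\W<8\pi$, the immersion is an embedding.
\end{lemma}

Now let $n=4$. A positively oriented adapted orthonormal frame identifies the tangent plane and the normal plane with $\C$, and then
\[
B^\circ(\zeta,\zeta)=a\zeta^2+b\bar\zeta^2 .
\]
The numbers $|a|$ and $|b|$ do not depend on the frame, even when $M$ is non-orientable. We have $\frac12|B^\circ|^2=2|a|^2+2|b|^2$, and the normal curvature is $K^\perp=2|a|^2-2|b|^2$. Put $\E_+=4\int|a|^2\dd A$ and $\E_-=4\int|b|^2\dd A$. Since $\int_M K^\perp\dd A=2\pi e(f)$,
\begin{equation}\label{eq-Epm}
\E_\pm(f)=\W(f)-2\pi\chi(M)\pm2\pi e(f).
\end{equation}
The inequalities $\E_\pm\ge0$ are Wintgen's \cite{Wi}. The integrands of $\E_\pm$ are preserved by orientation-preserving conformal maps, and exchanged by orientation-reversing ones. The integer $e(f)$ is even, because the normal bundle has $w_2=w_2(M)+w_1(M)^2=0$.

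\subsection{Weak immersions}
A \emph{weak immersion} is a map $f\in W^{2,2}\cap W^{1,\infty}$ such that $|\dd f(\xi)|\ge c|\xi|$ almost everywhere, for some $c>0$. The integrals $\W$, $\E$, $\E_\pm$ and $e=\frac1{2\pi}\int K^\perp\dd A$ are defined for such maps.

\begin{lemma}\label{lem-approx}
Every weak immersion of a closed surface is a limit of smooth immersions along which all these integrals converge. In particular \eqref{eq-GB} and \eqref{eq-Epm} hold, $\W\ge4\pi$, and $e$ is an even integer.
\end{lemma}

The proof is given in the Appendix. We also need three known local results. Here $D\subset\C$ is the unit disc, and the metric induced by a conformal immersion is written $e^{2u}|\dd z|^2$.

\begin{theorem}\label{thm-known}\
\begin{enumerate}[(i)]
\item {\rm(\cite{He}, \cite[Section 2]{KL})} There is $\gamma>0$ with the following property. Let $f_i:D\to\R^n$ be conformal immersions with bounded areas, $f_i(0)$ bounded and $\int|B_i|^2\dd A_i\le\gamma$. Then one of two alternatives holds along a subsequence. Either $u_i$ is locally uniformly bounded and $f_i$ converges weakly in $W^{2,2}_{\rm loc}$ to a weak conformal immersion, or $u_i\to-\infty$ and $f_i$ tends to a constant, locally uniformly.
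\item {\rm(\cite[Section 3]{KL})} Let $f$ be locally a weak conformal immersion of $D\setminus\{0\}$, with finite area and $\int|B|^2\dd A<\infty$. Then $f\in W^{2,2}$ near $0$, and $u-(m-1)\log|z|$ is bounded near $0$ for some integer $m\ge1$, called the multiplicity. For such a branched immersion of a closed Riemann surface, the multiplicities over any point add up to at most $\W/4\pi$.
\item {\rm(\cite{R08,R14})} A weak conformal immersion of $D$ which is critical for $\W$ under smooth compactly supported variations is smooth.
\end{enumerate}
\end{theorem}

In the first alternative of (i), the integrals $\W$, $\int|B|^2\dd A$ and $\E_\pm$ are lower semicontinuous. Indeed, each is the squared $L^2$ norm of an expression which is linear in $D^2f_i$, with bounded coefficients that converge almost everywhere along a subsequence.

\section{Non-orientable surfaces with energy below $8\pi$}\label{sec3}

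This section is devoted to the following theorem.

\begin{theorem}\label{thm-example}
Let $j\ge1$ and $0\le p,q\le j$. Let $M$ be the connected sum of the orientable surface of genus $j-1$ with $p+q$ projective planes. Then there are $\kappa>0$ and, for small $\varepsilon>0$, smooth immersions $F_\varepsilon:M\to\Sp^4$ with
\[
\W(F_\varepsilon)=8\pi-\kappa\varepsilon^2+O(\varepsilon^3),\qquad e(F_\varepsilon)=2(q-p).
\]
\end{theorem}

We first find the direction of the perturbation, and then describe the two models used at the branch points.

\subsection{An eigenfunction on a hyperelliptic curve}
Write $\Sp^4\subset\R^3\times\C$, and identify the great sphere $\Sp^2=\Sp^4\cap\R^3$ with the Riemann sphere, with coordinate $w$. Orient $\Sp^4$ by $T\Sp^2\oplus\C$. Let $\Sigma$ be the compact Riemann surface
\[
y^2=\mathrm i\,\frac{1-w^j}{1+w^j},
\]
and let $\Phi:\Sigma\to\Sp^2$ be the double cover given by $w$. It is branched at the $2j$ points where $w^{2j}=1$, so $\chi(\Sigma)=4-2j$. We call the $j$ zeros of $y$ the \emph{positive} branch points, and the $j$ poles the \emph{negative} ones. The symbols $\nabla$, $\Delta$ and $\dd A$ refer to the pull-back of the round metric.

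The maps $r_1(w,y)=(1/\bar w,\bar y)$ and $r_2(w,y)=(1/\bar w,-\bar y)$ generate a group of isometries of order four. A fundamental domain is
\[
\Omega=\{\operatorname{Re}y>0,\ \operatorname{Im}y>0\},
\]
which $\Phi$ maps isometrically onto the hemisphere $|w|<1$. The branch points cut $\partial\Omega$ into $2j$ equal arcs, on which $y$ is alternately real and imaginary.

For each branch point $x$, stereographic projection from $-\Phi(x)$ gives a positively oriented chart $(\omega,u)\in\C^2$ of $\Sp^4$. In this chart $\Sp^2=\{u=0\}$, and the metric is
\[
\frac{4(|\dd\omega|^2+|\dd u|^2)}{(1+|\omega|^2+|u|^2)^2}.
\]
We take $\omega$ holomorphic in $w$, and such that $\Phi(\Omega)$ is the upper half-plane. Near $x$ we use the coordinate $z$ on $\Sigma$ for which $\omega=z^2$ and $\Omega$ is the first quadrant. A function $v:\Sigma\to\C$ defines the normal field $(0,v)$ along $\Phi$. In the chart, this field has $u$-component $\frac12(1+|\omega|^2)v$.

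\begin{lemma}\label{lem-eigen}
There are $\lambda\in(0,2)$ and a smooth function $v:\Sigma\to\C$ with $\Delta v=-\lambda v$ such that, for some constants $c_x>0$,
\[
v=2c_xz+O(|z|^3)\ \text{ at positive points }x,\qquad v=2\mathrm i c_x\bar z+O(|z|^3)\ \text{ at negative points }x .
\]
\end{lemma}

\begin{proof}
Let $v_1>0$ be the normalized first eigenfunction of the hemisphere $\Omega$, with the Neumann condition on the arcs where $y$ is real and the Dirichlet condition on the other arcs. Its eigenvalue $\lambda$ is positive. The first Dirichlet eigenfunction of the hemisphere has eigenvalue $2$. It is admissible for the Rayleigh quotient but violates the Neumann condition, so $\lambda<2$.

Define $v_2$ in the same way, with the two conditions exchanged. The reflection of $\Omega$ in the meridian through any branch point exchanges the two kinds of arcs. Hence $v_2$ also has eigenvalue $\lambda$, and $v_2(z)=v_1(\mathrm i\bar z)$ in $\Omega$ near every branch point.

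Extend $v_1$ to $\Sigma$ so that it is even under $r_1$ and odd under $r_2$, and extend $v_2$ with the opposite parities. The extensions are weak solutions of $\Delta v_l=-\lambda v_l$. In a holomorphic coordinate this equation has smooth coefficients, also at the branch points. So $v_1$ and $v_2$ are smooth on $\Sigma$.

At a positive point, $y$ is real on the real $z$-axis. So $v_1$ is odd in $\operatorname{Re}z$ and even in $\operatorname{Im}z$, which gives $v_1=2c_x\operatorname{Re}z+O(|z|^3)$. Since $v_1$ is positive and superharmonic for $\operatorname{Re}z>0$, Hopf's lemma gives $c_x>0$. It follows that $v_2=2c_x\operatorname{Im}z+O(|z|^3)$. At a negative point the roles of the two axes are exchanged. Thus $v=v_1+\mathrm iv_2$ has the required expansions.
\end{proof}

For a smooth function $V:\Sigma\to\C=\R^2$ with $\Delta V\in L^2$, set
\[
\Q(V)=\frac14\int_\Sigma|\Delta V|^2\,\dd A-\frac12\int_\Sigma|\nabla V|^2\,\dd A .
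\]
The function of Lemma \ref{lem-eigen} satisfies
\begin{equation}\label{eq-Qneg}
\Q(v)=\tfrac14\lambda(\lambda-2)\int_\Sigma|v|^2\,\dd A<0 .
\end{equation}
Using a cut-off function at scale $\delta$, we modify $v$ in the discs $|z|<3\delta$. We obtain a smooth function $v_\delta$ which, for $|z|\le2\delta$, equals
\begin{equation}\label{eq-vdelta}
\frac{2c_xz}{1+|z|^4}\ \text{ at positive points},\qquad \frac{2\mathrm ic_x\bar z}{1+|z|^4}\ \text{ at negative points}.
\end{equation}
The $u$-component of $v_\delta$ is then exactly $c_xz$ or $\mathrm ic_x\bar z$ there. Let $\Sigma_\delta$ be the complement of the $2j$ discs $|z|<\delta$.

\begin{lemma}\label{lem-second}
For small $\delta$ we have $\Q(v_\delta)<0$, and
\begin{equation}\label{eq-Bochner}
\frac12\int_{\Sigma_\delta}|(\nabla^2v_\delta)^\circ|^2\,\dd A=\Q(v_\delta)+\sum_x\frac{\pi c_x^2}{2\delta^2}.
\end{equation}
\end{lemma}

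\begin{proof}
The difference $v-v_\delta$ is supported in the discs $|z|\le3\delta$. Its $z$-derivatives of order $l\le2$ are $O(|z|^{3-l})$, uniformly in $\delta$. The metric is comparable to $|z|^2|\dd z|^2$, so $\|\Delta(v-v_\delta)\|_{L^2}+\|\nabla(v-v_\delta)\|_{L^2}=O(\delta)$. The first claim now follows from \eqref{eq-Qneg}.

Write $V=v_\delta$ and let $0<r<\delta$. As the curvature is $1$, Bochner's formula gives
\[
\frac12\int_{\Sigma_r}|(\nabla^2V)^\circ|^2=\int_{\Sigma_r}\Big(\frac14|\Delta V|^2-\frac12|\nabla V|^2\Big)+\int_{\partial\Sigma_r}\Big(\frac14\partial_\nu|\nabla V|^2-\frac12\langle\Delta V,\partial_\nu V\rangle\Big),
\]
where $\nu$ is the outward conormal. By \eqref{eq-vdelta}, near $x$ we have $\Delta V=O(|z|)$ and $|\nabla V|^2=c_x^2/(2|z|^2)+O(|z|^2)$, and the second expansion may be differentiated. Therefore
\begin{equation}\label{eq-r}
\frac12\int_{\Sigma_r}|(\nabla^2V)^\circ|^2\,\dd A=\Q(V)+\sum_x\frac{\pi c_x^2}{2r^2}+o(1)\qquad\text{as } r\to0 .
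\end{equation}

The measure $|(\nabla^2V)^\circ|^2\dd A$ is the coefficient of $\varepsilon^2$ in $|B^\circ|^2\dd A$ for the variation of $\Phi$ by $\varepsilon V$. By conformal invariance we may compute it in the flat chart. There the variation is $c_x\omega^{1/2}$, up to an isometry of the $u$-plane, and its Hessian is trace-free with squared norm $c_x^2/(4|\omega|^3)$. The annulus $r<|z|<\delta$ covers $r^2<|\omega|<\delta^2$ twice. So it contributes
\[
\frac12\cdot4\pi\int_{r^2}^{\delta^2}\frac{c_x^2}{4s^3}\,s\,\dd s=\frac{\pi c_x^2}{2}\Big(\frac1{r^2}-\frac1{\delta^2}\Big)
\]
to the left side of \eqref{eq-r}. Subtracting these terms and letting $r\to0$ gives \eqref{eq-Bochner}.
\end{proof}

\subsection{Two minimal surfaces with the same end}
For $\rho>0$, consider the maps into $\C^2$
\[
X_\rho(z)=(z^2,\ 2\rho z),\qquad
Y_\rho(z)=\Big(z^2+\frac{\rho^4}{\bar z^2},\ \ 2\rho z-\frac{2\rho^3}{\bar z}\Big).
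\]
The first is a complex curve. The second is Oliveira's surface \cite{Ol}, and it is invariant under the free involution $z\mapsto-\rho^2/\bar z$. For $\rho<\delta$, we regard $X_\rho$ as a map on the disc $|z|\le\delta$. We regard $Y_\rho$ as a map on the M\"obius band obtained from $\rho\le|z|\le\delta$ by identifying $z$ with $-z$ on $|z|=\rho$.

\begin{lemma}\label{lem-necks}
Both maps are minimal immersions. For fixed $\delta$ and $\rho\to0$,
\begin{align*}
\E(X_\rho)&=2\pi-\frac{2\pi\rho^2}{\delta^2}+O(\rho^4),& \int_{X_\rho}K^\perp\dd A&=2\pi+O(\rho^2),\\
\E(Y_\rho)&=4\pi-\frac{2\pi\rho^2}{\delta^2}+O(\rho^4),& \int_{Y_\rho}K^\perp\dd A&=-2\pi+O(\rho^2).
\end{align*}
\end{lemma}

\begin{proof}
Both maps have the form $(g_1+\bar h_1,\,g_2+\bar h_2)$, with holomorphic $g_l$, $h_l$ satisfying $g_1'h_1'+g_2'h_2'=0$. Hence they are harmonic and conformal. With $\gamma_+=g_2'/g_1'$ and $\gamma_-=h_2'/g_1'$, the induced metric is
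\[
|g_1'|^2(1+|\gamma_+|^2)(1+|\gamma_-|^2)\,|\dd z|^2 .
\]
The meromorphic functions $\gamma_\pm$ are the two components of the Gauss map, and (see \cite{HO})
\[
\E_\pm=\int\frac{4|\gamma_\pm'|^2}{(1+|\gamma_\pm|^2)^2}\,\dd(\operatorname{Re}z)\,\dd(\operatorname{Im}z).
\]

For $X_\rho$ we have $\gamma_+=\rho/z$ and $\gamma_-=0$. For $Y_\rho$ we have $\gamma_+=\rho/z$ and $\gamma_-=\rho^3/z^3$. In both cases the metric is nondegenerate. The integral above for $\gamma=(\rho/z)^m$, taken over $|z|\le r$, equals $4\pi m\,r^{2m}/(\rho^{2m}+r^{2m})$. Thus
\begin{align*}
\E_+(X_\rho)&=\frac{4\pi\delta^2}{\rho^2+\delta^2},&\E_-(X_\rho)&=0,\\
\E_+(Y_\rho)&=\frac{4\pi\delta^2}{\rho^2+\delta^2}-2\pi,&\E_-(Y_\rho)&=\frac{12\pi\delta^6}{\rho^6+\delta^6}-6\pi .
\end{align*}
The lemma follows from $\E=\frac12(\E_++\E_-)$ and $\int K^\perp\dd A=\frac12(\E_+-\E_-)$.
\end{proof}

\subsection{The comparison surfaces}

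\begin{proof}[Proof of Theorem \ref{thm-example}]
Fix $\delta$ as in Lemma \ref{lem-second}. Choose $p$ positive and $q$ negative branch points. Replace the discs $|z|\le\delta$ around them by M\"obius bands. The resulting surface is $M$, and
\[
\chi(M)=4-2j-p-q .
\]

At a branch point $x$, put $\rho=\varepsilon c_x/2$. In the chart at $x$, take as model $Y_\rho$ if $x$ is a chosen point, and $X_\rho$ otherwise. If $x$ is negative, compose the model with the reflection $(\omega,u)\mapsto(\omega,\mathrm i\bar u)$. On $\Sigma_\delta$ consider
\[
G_\varepsilon=\frac{(\Phi,\ \varepsilon v_\delta)}{\sqrt{1+\varepsilon^2|v_\delta|^2}} .
\]
By \eqref{eq-vdelta}, the model and $G_\varepsilon$ differ by $O(\varepsilon^2)$ in $C^2$ on the fixed annulus $\delta\le|z|\le2\delta$. We join them there, in the chart, with a cut-off function independent of $\varepsilon$. For small $\varepsilon$ this gives a smooth immersion $F_\varepsilon:M\to\Sp^4$. It equals the models on $|z|\le\delta$, and
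\[
F_\varepsilon=(\Phi,\varepsilon v_\delta)+O(\varepsilon^2)\quad\text{in }C^2(\Sigma_\delta).
\]

On the compact set $\Sigma_\delta$, the map $\Phi$ is a totally geodesic immersion. So there $B^\circ=\varepsilon(\nabla^2v_\delta)^\circ+O(\varepsilon^2)$ uniformly. By Lemma \ref{lem-second}, the contribution of $\Sigma_\delta$ to $\E(F_\varepsilon)$ is
\[
\varepsilon^2\Q(v_\delta)+\sum_x\frac{\pi\varepsilon^2c_x^2}{2\delta^2}+O(\varepsilon^3).
\]
By Lemma \ref{lem-necks} and conformal invariance, the $2j$ models contribute
\[
4\pi j+2\pi(p+q)-\sum_x\frac{\pi\varepsilon^2c_x^2}{2\delta^2}+O(\varepsilon^4).
\]
The two sums cancel. Adding $2\pi\chi(M)$, we obtain
\[
\W(F_\varepsilon)=8\pi+\varepsilon^2\Q(v_\delta)+O(\varepsilon^3),
\]
so we may take $\kappa=-\Q(v_\delta)$.

The integral of $K^\perp$ over $\Sigma_\delta$ is $O(\varepsilon^2)$, and a reflection changes the sign of $K^\perp$. Hence $e(F_\varepsilon)=(j-2p)-(j-2q)+O(\varepsilon^2)$. Since $e(F_\varepsilon)$ is an integer, it equals $2(q-p)$.
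\end{proof}

\begin{corollary}\label{cor-8pi}
If $k\ge1$, $e\equiv2k\pmod4$ and $3|e|\le2k+4$, then $\beta(N_k,e)<8\pi$. In particular, $\beta_n(N_k)<8\pi$ for all $k\ge1$ and $n\ge4$.
\end{corollary}

\begin{proof}
When $p+q\ge1$, the surface in Theorem \ref{thm-example} is $N_k$ with $k=2j-2+p+q$. If $e=0$, then $k$ is even, and we take $j=k/2$ and $p=q=1$. If $e>0$, we take $p=0$, $q=e/2$ and $j=(k+2-q)/2$. The congruence makes $j$ an integer, and the inequality says that $q\le j$. The case $e<0$ follows by reflection. For every $k$, one of the values $e=0$, $e=2$ satisfies the hypotheses.
\end{proof}

\section{Existence of minimizers below $8\pi$}\label{sec4}

By a \emph{class} $\CC$ we mean either the set of all immersions of $M$ into $\Sp^n$ or, when $n=4$, the set of those with a given Euler number. Let $\beta(\CC)$ be the infimum of $\W$ over $\CC$. By Lemma \ref{lem-approx}, it does not change if weak immersions are allowed.

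\begin{theorem}\label{thm-exist}
Let $M$ be any closed connected surface and let $n\ge4$. If $\beta(\CC)<8\pi$, then $\beta(\CC)$ is attained by a smooth embedding in $\CC$.
\end{theorem}

The proof uses three lemmas. In this section, M\"obius transformations preserve the orientation of $\Sp^n$, and we pass to subsequences without changing the notation. In the first two lemmas, $f_i:M\to\Sp^n$ are smooth immersions with $\limsup\W(f_i)<8\pi$.

\subsection{Limits of immersions}

\begin{lemma}\label{lem-limit}
Let $\Gamma$ be a closed connected surface with a conformal structure, and let $P\subset\Gamma$ be finite. Suppose that a sequence of domains exhausting $\Gamma\setminus P$ is embedded in $M$, in such a way that the conformal structures induced by $f_i$ converge smoothly to that of $\Gamma$. Then, after M\"obius transformations, there is a finite set $S\supset P$ such that $f_i\to f$ on $\Gamma\setminus S$ as in the first alternative of Theorem \ref{thm-known}(i). The limit is a weak conformal immersion $f:\Gamma\to\Sp^n$, and $\W(f)\le\liminf\W(f_i)$.
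\end{lemma}

\begin{proof}
Fix a smooth probability measure $\mu$ with compact support in $\Gamma\setminus P$. By the balancing lemma \cite{LY}, we may assume that $\int f_i\,\dd\mu=0$ in $\R^{n+1}$.

As immersions into $\R^{n+1}$, the $f_i$ have bounded area and bounded $\int|B_i|^2\dd A_i$. So outside a finite set $S\supset P$, each point has a disc around it to which Theorem \ref{thm-known}(i) applies. Here we use isothermal coordinates for $f_i$ which converge smoothly to those of $\Gamma$. Since $\Gamma\setminus S$ is connected, the same alternative holds on all these discs. In the second alternative, $f_i$ would tend to a constant unit vector $\mu$-almost everywhere, which contradicts the balancing. So the first alternative holds.

By lower semicontinuity, the limit has finite area, finite $\int|B|^2\dd A$, and $\W(f)\le\liminf\W(f_i)<8\pi$. By Theorem \ref{thm-known}(ii), it extends to a branched immersion of $\Gamma$. Suppose that some point has multiplicity at least $2$. If $\Gamma$ is orientable, then $\W(f)\ge8\pi$. If not, the lift of $f$ to the orientation cover has total multiplicity at least $4$ over one point, so $2\W(f)\ge16\pi$. Both are impossible, so $f$ is a weak immersion.
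\end{proof}

\subsection{Splitting along a long cylinder}

\begin{lemma}\label{lem-split}
Suppose that $M$, with the conformal structure induced by $f_i$, contains a conformally embedded annulus $\{R_i^{-1}<|z|<R_i\}$, where $R_i\to\infty$. Then, along a subsequence, the core circle separates $M$. Let $M'$ and $M''$ be the closed surfaces obtained by capping the two sides with discs. There are weak immersions $f_i'$ of $M'$ and $f_i''$ of $M''$ with
\[
\W(f_i')+\W(f_i'')=\W(f_i)+4\pi+o(1).
\]
If $n=4$, then also $e(f_i')+e(f_i'')=e(f_i)$ for large $i$.
\end{lemma}

\begin{proof}
\emph{Step 1: a flat annulus.} Apply Lemma \ref{lem-limit} with $\Gamma=\C\cup\{\infty\}$ and $P=\{0,\infty\}$. Project stereographically from a point outside the images of $f$ and of all the $f_i$, and translate so that $f(0)=0$. The measures $|B_i|^2\dd A_i$, now computed in $\R^n$, have bounded mass. We may assume that they converge on $\C^*=\C\setminus\{0\}$ to a finite measure $m$. Then $m(\{0<|z|\le r\})\to0$ as $r\to0$.

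The maps $f(rz)/r$ are uniformly Lipschitz on compact sets, and their second derivatives tend to $0$ in $L^2_{\rm loc}$ as $r\to0$. So along a sequence of radii they converge to a linear conformal injection $L$. After a similarity, $L(z)=(z,0)$. A diagonal argument gives radii $r_i\to0$ such that $h_i(z)=f_i(r_iz)/r_i$ satisfies
\[
h_i\to L\ \text{ in }C^0_{\rm loc}\cap W^{1,2}_{\rm loc}(\C^*),\qquad \int|B_{h_i}|^2\dd A\to0\ \text{ on compact subsets of }\C^* .
\]
By Theorem \ref{thm-known}(i), the conformal factors $u_i$ of $h_i$ are locally bounded. Hence the flat Laplacian of $h_i$, which equals $2e^{2u_i}H_i$, tends to $0$ in $L^2_{\rm loc}$. It follows that $h_i\to L$ strongly in $W^{2,2}_{\rm loc}(\C^*)$. From now on $h_i$ also denotes the rescaled immersion of the whole of $M$.

\emph{Step 2: the circle separates.} Suppose that it does not. Fix a large $R$. The complement $M_R$ of the annulus $\{R^{-1}<|z|<R\}$ is then connected. On its two boundary circles, $|h_i|$ is close to $R^{-1}$ and to $R$. So there is a point $\xi\in h_i(M_R)$ with $|\xi|=1$. Away from the preimages of $\xi$,
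\[
\Delta_{h_i}\log|h_i-\xi|^2=\Big|H+\frac{2(h_i-\xi)^\perp}{|h_i-\xi|^2}\Big|^2-|H|^2 ,
\]
and each preimage adds a point mass $4\pi$ to the left side. Integration over $M_R$ gives
\[
\W(f_i)\ge4\pi-2\int_{\partial M_R}\frac{\langle h_i-\xi,\nu\rangle}{|h_i-\xi|^2}\,\dd s ,
\]
where $\nu$ is the outward conormal of $M_R$.

By Step 1, $h_i\to L$ uniformly and $\dd h_i\to\dd L$ in $L^2$ on both circles. On $|z|=R^{-1}$ the boundary integral is $O(R^{-1})+o(1)$. On $|z|=R$ the conormal points towards the origin, so the integral is $-2\pi+O(R^{-1})+o(1)$. Letting $i\to\infty$ and then $R\to\infty$, we get $\liminf\W(f_i)\ge8\pi$. This is a contradiction.

\emph{Step 3: capping.} By Fubini's theorem, there are radii in $[1,2]$ such that $h_i-L$ and its derivatives up to order two tend to $0$ in $L^2$ on the circles of these radii. After rescaling, the radii equal $1$. Write $z=(1+s)e^{\mathrm i\theta}$. Let $\varphi_0$ and $\varphi_1$ be the restrictions of $h_i-L$ and $\partial_s(h_i-L)$ to $s=0$. Then $\varphi_0\to0$ in $W^{2,2}(\Sp^1)$ and $\varphi_1\to0$ in $W^{1,2}(\Sp^1)$.

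Take a cut-off function $\eta$ which equals $1$ near $0$ and is supported in $(-\frac12,\frac12)$, and set
\[
L_i=L+\eta(s)\Big(\varphi_0(\theta)+\int_\theta^{\theta+s}\varphi_1(t)\,\dd t\Big).
\]
Then $L_i$ agrees with $h_i$ to first order along $|z|=1$, and $L_i-L\to0$ in $C^1\cap W^{2,2}(\C)$. So $L_i$ is an immersion of $\C$ with $\E(L_i)\to0$. Since it equals $L$ near infinity, it extends to an immersion of $\C\cup\{\infty\}$ into $\Sp^n$.

Cut $M$ along $|z|=1$. Cap the side containing $1<|z|<2$ with $L_i|_{\{|z|\le1\}}$, and cap the other side with $L_i|_{\{1\le|z|\le\infty\}}$. We obtain piecewise smooth $C^1$ immersions $f_i'$ and $f_i''$ with
\[
\E(f_i')+\E(f_i'')=\E(f_i)+\E(L_i).
\]
Since $\chi(M')+\chi(M'')=\chi(M)+2$, the energy identity follows from \eqref{eq-GB}. When $n=4$, the integrals of $K^\perp$ add up in the same way, with an error of at most $\E(L_i)$. The Euler numbers are integers, so they add up exactly for large $i$.
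\end{proof}

\subsection{Connected sums and the proofs of the main theorems}
The first statement of the next lemma is due to Bauer and Kuwert \cite{BK}. The obstruction in the second statement appears in \cite{BHM}. We give a short proof of both in the Appendix.

\begin{lemma}\label{lem-sum}
Let $f_l:M_l\to\Sp^n$, $l=1,2$, be smooth immersions of closed connected surfaces, neither of them totally umbilic. Then there is a smooth immersion $f$ of $M_1\#M_2$ with
\[
\W(f)<\W(f_1)+\W(f_2)-4\pi .
\]
If $n=4$, one can also require $e(f)=e(f_1)+e(f_2)$, unless $\E_+(f_1)=\E_+(f_2)=0$ or $\E_-(f_1)=\E_-(f_2)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
We argue by induction on $2-\chi(M)$. For $M=\Sp^2$, the class contains an embedding by Lemma \ref{lem-LY}. If $n=4$, this embedding has Euler number $0$. So the round sphere lies in $\CC$ and is a minimizer.

Now let $M\ne\Sp^2$, write $\beta=\beta(\CC)$, and let $f_i\in\CC$ be a minimizing sequence. Let $g_i$ be a metric of constant curvature $1$, $0$ or $-1$ which is conformal to the induced metric. In the flat case we take it to have area one.

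\emph{Case 1: the injectivity radius of $g_i$ tends to $0$ along a subsequence.} Then $M$ contains conformal annuli whose moduli tend to infinity and whose core circles are not contractible. For flat tori and Klein bottles this is immediate. For hyperbolic metrics it follows from the collar lemma \cite{Bu}, applied to the orientation cover. If the short geodesic is one-sided, we use its collar with the geodesic removed.

Apply Lemma \ref{lem-split}. The core circle does not bound a disc, so neither $M'$ nor $M''$ is a sphere. Hence both have larger Euler characteristic than $M$. Along a subsequence their topological types are constant. When $n=4$, so are the Euler numbers of $f_i'$ and $f_i''$, which are bounded by \eqref{eq-Epm}. We obtain classes $\CC'$ and $\CC''$, of the same kind as $\CC$, with
\begin{equation}\label{eq-Douglas}
\beta(\CC')+\beta(\CC'')-4\pi\le\beta<8\pi .
\end{equation}
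Both infima are at least $4\pi$, so both are below $8\pi$. By induction they are attained by smooth immersions $f'$ and $f''$. Their domains are not spheres, so they are not totally umbilic and their energies exceed $4\pi$.

The exceptional case of Lemma \ref{lem-sum} cannot occur. Indeed, in that case \eqref{eq-Epm} shows that $\W(f')$ and $\W(f'')$ are multiples of $2\pi$. Both would then be at least $6\pi$, contrary to \eqref{eq-Douglas}. So Lemma \ref{lem-sum} and \eqref{eq-Douglas} give an immersion in $\CC$ with energy less than $\beta$. This contradiction shows that Case 1 does not occur.

\emph{Case 2: the injectivity radius is bounded below.} By the compactness theorem of Mumford and Cheeger (see \cite{Bu,Pe}), we may reparametrize so that $g_i$ converges smoothly. Lemma \ref{lem-limit}, with $\Gamma=M$ and $P=\emptyset$, gives a weak conformal immersion $f:M\to\Sp^n$ with $\W(f)\le\beta$.

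Suppose that $\CC$ prescribes the Euler number $e$. By lower semicontinuity on compact subsets of $M\setminus S$, we have $\E_\pm(f)\le\liminf\E_\pm(f_i)$. By \eqref{eq-Epm}, this means that
\[
\W(f)+2\pi|e(f)-e|\le\beta<8\pi .
\]
Since $\W(f)\ge4\pi$, we get $|e(f)-e|<2$. Both numbers are even, so $e(f)=e$.

Thus $f$ minimizes $\W$ among the weak immersions in its class. Project it stereographically into $\R^n$. For a smooth map $\phi$ and small $t$, the map $f+t\phi$ is a weak immersion. When $n=4$, its Euler number is an integer which depends continuously on $t$, so it is constant. Hence $f$ is a critical point of $\W$. It is smooth by Theorem \ref{thm-known}(iii), and it is an embedding by Lemma \ref{lem-LY}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-euler}]
Combine Corollary \ref{cor-8pi} with Theorem \ref{thm-exist}.
\end{proof}

\begin{remark}\
\begin{enumerate}
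\item If $\beta(N_k,e)<8\pi$, then the class contains an embedding, so $e\equiv2k\pmod4$. Moreover $|e|\le k+1$, by \eqref{eq-Epm}. For $k\in\{1,2,3,4,6,7,10\}$ these necessary conditions coincide with the hypotheses of Theorem \ref{thm-euler}. For $k=2$ this agrees with \cite{BHM}. The first case that we cannot decide is $k=5$, $|e|=6$.
\item By \cite[Section 1]{CLW}, which builds on \cite{BeK}, an immersion into $\R^4$ with $e\neq0$ has $\W\ge6\pi$, with equality only for the Veronese surface. As our infima are attained, the classes of Theorem \ref{thm-euler} with $k\ge3$ and $e\ne0$ satisfy $6\pi<\beta(N_k,e)<8\pi$.
\end{enumerate}
\end{remark}

\appendix
\section{Auxiliary lemmas}

\subsection{Proof of Lemma \ref{lem-approx}}
The argument is standard; compare \cite{KL}. We may assume that $f$ takes values in $\R^n$. Mollify $f$ at scale $t$ in finitely many charts, and combine the results by a partition of unity. This gives smooth, uniformly Lipschitz maps $f_t$ which converge to $f$ in $W^{2,2}$.

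Let $D_t(x)$ be the coordinate disc of radius $t$ around $x$. Poincar\'e's inequality in dimension two gives
\[
\frac1{t^2}\int_{D_t(x)}|\dd f-\dd f_t(x)|^2\le C\int_{D_{Ct}(x)}\big(|D^2f|^2+1\big).
\]
The right side tends to $0$ uniformly in $x$. So $\dd f_t(x)$ is uniformly close to a value of $\dd f$ near $x$. Hence, for small $t$, the maps $f_t$ are immersions with a uniform constant $c$. Each integrand in question is a quadratic form in $D^2f_t$, whose coefficients are bounded and depend continuously on $\dd f_t$. Therefore the integrals converge. \qed

\subsection{Proof of Lemma \ref{lem-sum}}
\emph{Step 1: normalization.} Write $\R^n=\C\times\R^{n-2}$. Choose non-umbilic points on the two surfaces. After orientation-preserving M\"obius transformations, $f_l$ is near the chosen point the graph over a disc in $\C$ of
\[
P_l(x,x)+O(|x|^3),
\]
where $P_l\neq0$ is a trace-free symmetric bilinear form. Here and below, the remainders may be differentiated twice.

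The inversion $I(x,u)=(\bar x,u)/(|x|^2+|u|^2)$ preserves the orientation. It turns the local graph of $f_1$ into the graph, over the exterior of a disc, of
\[
p_0(x)+O(|x|^{-1}),\qquad p_0(x)=\frac{P(x,x)}{|x|^2},\qquad P(x,x):=P_1(\bar x,\bar x).
\]

We claim that we can arrange $\langle P,P_2\rangle>0$. The group $O(2)\times O(n-2)$ acts irreducibly on the trace-free forms, and one of its elements acts as $-1$. So the inequality holds after we move $f_2$ by a suitable element of this group.

When $n=4$ and the Euler number matters, we may only use $SO(2)\times SO(2)$. Write $P_l(\zeta,\zeta)=a_l\zeta^2+b_l\bar\zeta^2$. Then
\[
\langle P,P_2\rangle=4\operatorname{Re}(b_1\bar a_2+a_1\bar b_2).
\]
The group rotates $a_2$ and $b_2$ by independent phases, so we can make this equal to $4(|b_1||a_2|+|a_1||b_2|)$. Neither surface is totally umbilic. Hence, outside the exceptional case, the two points can be chosen so that this number is positive.

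\emph{Step 2: gluing.} For small $\alpha>0$, put $r=\alpha^{2/3}$ and $R=\alpha^{1/3}$. The end of $\alpha\,I\circ f_1$ and the local piece of $f_2$ are the graphs of
\[
U_1=\alpha p_0+O(\alpha^2|x|^{-1}),\qquad U_2=q_0+O(|x|^3),\qquad q_0(x)=P_2(x,x).
\]
Let $\eta_1$ be a cut-off function at scale $R$, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$. Let $\eta_2$ be a cut-off function at scale $r$, equal to $0$ for $|x|\le r$ and to $1$ for $|x|\ge2r$.

Remove the end $|x|>r$ from $\alpha\,I\circ f_1$, and the disc $|x|<2R$ from $f_2$. Join the remaining parts by the graph of
\[
U=\eta_1U_1+\eta_2U_2\qquad\text{over }\mathcal A=\{r\le|x|\le2R\}.
\]
This gives a smooth immersion $f$ of $M_1\#M_2$. Writing $\E[\,\cdot\,]$ for the energy of a graph over $\mathcal A$, we have
\begin{equation}\label{eq-glue}
\E(f)-\E(f_1)-\E(f_2)\le\E[U]-\E[U_1]-\E[U_2].
\end{equation}

\emph{Step 3: the energy.} In this step $\Delta$ is the flat Laplacian. A graph with small slope satisfies
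\[
\E[V]=\frac12\int_{\mathcal A}|(D^2V)^\circ|^2+O\Big(\int_{\mathcal A}|DV|^2|D^2V|^2\Big).
\]
Each of the three graphs has $|DV|+|x||D^2V|\le C(\alpha|x|^{-1}+|x|)$. So the error is $O(\alpha^4r^{-4}+R^4)=O(\alpha^{4/3})$. Replacing $U_1$ by $\eta_1U_1$ changes the quadratic integral by $O(\alpha^2R^{-2})$, and replacing $U_2$ by $\eta_2U_2$ changes it by $O(r^2)$. Both are $O(\alpha^{4/3})$. The right side of \eqref{eq-glue} is therefore
\[
\int_{\mathcal A}\big\langle(D^2(\eta_1U_1))^\circ,(D^2(\eta_2U_2))^\circ\big\rangle+O(\alpha^{4/3})
=\frac12\int_{\mathcal A}\big\langle\Delta(\eta_1U_1),\Delta(\eta_2U_2)\big\rangle+O(\alpha^{4/3}).
\]
The integration by parts has no boundary terms, because on each boundary circle one of the two factors vanishes to infinite order.

Since $q_0$ is harmonic, $\Delta(\eta_2U_2)=\Delta(\eta_2q_0)+O(|x|)$, and the first term is supported in $r\le|x|\le2r$. So the last integral equals
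\[
\alpha\int_{|x|\le 2r}\langle\Delta p_0,\Delta(\eta_2q_0)\rangle+O(\alpha R+\alpha^2r^{-1}),
\]
and this error is again $O(\alpha^{4/3})$. The function $\Delta p_0=-4P(x,x)/|x|^4$ is harmonic away from $0$. Green's formula gives
\[
\int_{|x|\le 2r}\langle\Delta p_0,\Delta(\eta_2q_0)\rangle
=-16\int_0^{2\pi}\big\langle P(e^{\mathrm i\theta},e^{\mathrm i\theta}),P_2(e^{\mathrm i\theta},e^{\mathrm i\theta})\big\rangle\,\dd\theta=-8\pi\langle P,P_2\rangle .
\]
Hence
\[
\E(f)\le\E(f_1)+\E(f_2)-4\pi\alpha\langle P,P_2\rangle+O(\alpha^{4/3}).
\]
For small $\alpha$, the strict inequality for $\W$ now follows from \eqref{eq-GB}.

Finally let $n=4$, and suppose that only orientation-preserving maps were used. The integral of $|B^\circ|^2$ over the removed pieces and over the graph of $U$ tends to $0$ with $\alpha$. So the same holds for $|K^\perp|$, and $e(f)=e(f_1)+e(f_2)$ for small $\alpha$. \qed

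\begin{thebibliography}{99}
\small

\bibitem{BK} Bauer M., Kuwert E.
\emph{Existence of minimizing Willmore surfaces of prescribed genus},
Int. Math. Res. Not. (2003), no. 10, 553--576.

\bibitem{BeK} Bernstein J., Ketover D.
\emph{Willmore energy and minimal fillings},
arXiv:2610.26331 (2026).

\bibitem{BHM} Breuning P., Hirsch J., M\"ader-Baumdicker E.
\emph{Existence of minimizing Willmore Klein bottles in Euclidean four-space},
Geom. Topol. 21 (2017), 2485--2526.

\bibitem{Bu} Buser P.
\emph{Geometry and spectra of compact Riemann surfaces},
Birkh\"auser, Boston, 1992.

\bibitem{CLW} Carlotto A., Li Y., Wang Z.
\emph{Morse index characterization of the Veronese projective plane},
arXiv:2610.35820 (2026).

\bibitem{He} H\'elein F.
\emph{Harmonic maps, conservation laws and moving frames},
2nd ed., Cambridge University Press, 2002.

\bibitem{HM} Hirsch J., M\"ader-Baumdicker E.
\emph{A note on Willmore minimizing Klein bottles in Euclidean space},
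Adv. Math. 319 (2017), 67--75.

\bibitem{Hi} Hirsch M. W.
\emph{Immersions of manifolds},
Trans. Amer. Math. Soc. 93 (1959), 242--276.

\bibitem{HO} Hoffman D., Osserman R.
\emph{The Gauss map of surfaces in $\R^3$ and $\R^4$},
Proc. London Math. Soc. (3) 50 (1985), 27--56.

\bibitem{KP} K\"uhnel W., Pinkall U.
\emph{On total mean curvatures},
Quart. J. Math. Oxford (2) 37 (1986), 437--447.

\bibitem{K89} Kusner R. B.
\emph{Comparison surfaces for the Willmore problem},
Pacific J. Math. 138 (1989), 317--345.

\bibitem{K96} Kusner R. B.
\emph{Estimates for the biharmonic energy on unbounded planar domains, and the existence of surfaces of every genus that minimize the squared-mean-curvature integral},
in: Elliptic and Parabolic Methods in Geometry, A K Peters, 1996, 67--72.

\bibitem{KL} Kuwert E., Li Y.
\emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$},
Comm. Anal. Geom. 20 (2012), 313--340.

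\bibitem{LS} Lamm T., Sch\"atzle R. M.
\emph{Conformal Willmore tori in $\R^4$},
J. Reine Angew. Math. 742 (2018), 281--301.

\bibitem{La} Lawson H. B.
\emph{Complete minimal surfaces in $S^3$},
Ann. of Math. 92 (1970), 335--374.

\bibitem{LY} Li P., Yau S.-T.
\emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces},
Invent. Math. 69 (1982), 269--291.

\bibitem{MN} Marques F. C., Neves A.
\emph{Min-max theory and the Willmore conjecture},
Ann. of Math. 179 (2014), 683--782.

\bibitem{Ma} Massey W. S.
\emph{Proof of a conjecture of Whitney},
Pacific J. Math. 31 (1969), 143--156.

\bibitem{NW1} Ni R., Wang P.
\emph{Willmore energy estimates for Klein bottles},
arXiv:2609.36519 (2026).

\bibitem{NW2} Ni R., Wang P.
\emph{The Willmore conjecture for $2$-tori in the $n$-sphere},
arXiv:2612.14351 (2026).

\bibitem{Ol} de Oliveira M. E. G. G.
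\emph{Some new examples of nonorientable minimal surfaces},
Proc. Amer. Math. Soc. 98 (1986), 629--636.

\bibitem{Pe} Petersen P.
\emph{Riemannian geometry},
3rd ed., Springer, 2016.

\bibitem{R08} Rivi\`ere T.
\emph{Analysis aspects of Willmore surfaces},
Invent. Math. 174 (2008), 1--45.

\bibitem{R14} Rivi\`ere T.
\emph{Variational principles for immersed surfaces with $L^2$-bounded second fundamental form},
J. Reine Angew. Math. 695 (2014), 41--98.

\bibitem{Si} Simon L.
\emph{Existence of surfaces minimizing the Willmore functional},
Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{Wi} Wintgen P.
\emph{Sur l'in\'egalit\'e de Chen--Willmore},
C. R. Acad. Sci. Paris S\'er. A--B 288 (1979), A993--A995.

\end{thebibliography}
\end{document}
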